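# Distortion of Knots of Bounded Genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how far the distortion δ of a knot and its genus g determine the knot. A fibered, alternating or positive knot lies in the 1-skeleton of a triangulation of S³ with O(g⁴δ log δ) tetrahedra. Hence only finitely many such knots have bounded genus and bounded distortion. For arbitrary knots this finiteness fails already in genus two, but it holds for Alexander polynomials and for concordance classes.

**Contents.** §1. Introduction. §2. Upper bound for complexity. §3. Spanning surfaces and balls. §4. Proof of Theorem 1. §5. Consequences.

## §1. Introduction

### 1.1. Outlook

The *distortion* of a rectifiable simple closed curve γ ⊂ ℝ³ is

$$\delta(\gamma)=\sup_{x\ne y}\frac{d_\gamma(x,y)}{|x-y|}\ \ge\ \frac\pi2,$$

where d_γ is the distance along the curve. The distortion δ(K) of a tame knot is the infimum over its representatives. In 1983 Gromov [7] asked whether δ is bounded on the set of all knots. Pardon [14] showed that it is not: δ(T_{p,q}) ≥ min(p,q)/160 for torus knots. Further lower bounds are due to Gromov and Guth [8], to Blair, Campisi, Taylor and Tomova [3], and to Vasudevan [17].

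These bounds come from counting the intersections of the curve with spheres or boxes. They stay bounded on the simplest infinite families, such as the twist knots and the knots T_{2,q}. For the latter, Pardon asked whether δ tends to infinity. Studer [16] proved that δ(T_{2,q}) ≤ 7q/log q for q ≥ 50 and asked whether this is the true order.

The underlying difficulty is that infinitely many knots have bounded distortion, for instance the connected sums of trefoils (see [8, 14]). In that example the genus grows. This suggests the following problem.

*Does the distortion tend to infinity along every infinite family of knots of bounded genus?*

We solve this problem. The answer is positive for fibered, alternating and positive knots, with an estimate whose dependence on δ is sharp. It is negative in general. Theorem 1 below shows that the failure always comes from band sums of a special kind.

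The statements and the counterexample occupy the rest of §1. In §2 we build small triangulations from surfaces of small genus. In §3 we study how a spanning surface can meet many balls. The main theorem is proved in §4, and its consequences in §5.

Several tools are borrowed. Cutting space into boxes by averaging, and following the boxes that meet a surface essentially, is Pardon's method [14]. Seifert surfaces are used to study distortion in [17]. The parallel blocks of §2 form the parallelity bundle of Lackenby [9]; compare [1]. Spines of a surface are selected inside its intersection with a 2-complex by Anisov [2, §3.2], and are used by Lackenby and Purcell [10]. Our choice of the spine by a minimum spanning tree (§2.2) appears to be new.

### 1.2. Definitions and statements

All knots are tame. We write X ≲ Y if X ≤ CY for an absolute constant C.

**Definition 1.** The *complexity* Δ(K) is the least number of tetrahedra in a simplicial triangulation of S³ whose 1-skeleton contains K.

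Only finitely many knots have complexity below a given bound. Also Δ(K₀ # … # K_s) ≲ ΣΔ(K_i): subdivide, remove tetrahedra that meet the knots in single edges, and glue.

**Definition 2.** By b(K) we denote the least first Betti number of a connected surface, orientable or not, bounded by K. A surface attaining this number is *minimal*.

Thus b(K) ≤ 2g(K), and b(T_{2,q}) = 1.

**Definition 3.** A *band sum* of K₀, …, K_s is a knot obtained from their totally split union by surgery along s disjoint bands.

We write π(K) for the knot group. A group is *perfect* if it equals its commutator subgroup.

**Theorem 1.** *Let K be a nontrivial knot, b = b(K) and δ = δ(K). Then K is a band sum of knots whose connected sum J has the following properties:*

1. *Δ(J) ≲ b⁴δ log δ;*
2. *there is an epimorphism π(K) → π(J) with perfect kernel that preserves the meridian and the longitude.*

**Theorem 2.** *Let K be a nontrivial knot that is fibered or homogeneous (for example, alternating or positive). Then Δ(K) ≲ b⁴δ log δ. In particular, only finitely many such knots have bounded genus and bounded distortion.*

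**Corollary 1.** *The knots of bounded genus and bounded distortion have finitely many Alexander polynomials and lie in finitely many smooth concordance classes.*

### 1.3. Example: knots of genus two

Theorem 2 does not extend to all knots.

**Theorem 3.** *There are infinitely many knots of genus at most 2 with uniformly bounded distortion.*

*Proof.* We use a chain stitch, as in Fox's curve [5]. Fix three rays from the origin. On each sphere centered at the origin they mark three points x₁, x₂, x₃. In the shell 1/2 ≤ |x| ≤ 1 take three disjoint arcs:

- one joining the outer points x₁ and x₂;
- one joining the outer point x₃ to the inner point x₁;
- one joining the inner points x₂ and x₃.

Stack N scaled copies of this tangle. In the inner ball put an arc x₁x₂ and a wedge of two circles joined to x₃ by a stem. In the outer ball of S³ put an arc x₂x₃ and a wedge of two circles joined to x₁ by a stem. The resulting graph G_N consists of two wedges joined by one long edge.

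By Myers [13, Theorem 1.1], a union of arcs in a compact orientable 3-manifold that meets each boundary sphere at least twice is homotopic, relative to its endpoints, to one whose exterior is irreducible with incompressible boundary. So we may assume that all N + 2 pieces of the exterior E_N of G_N have these properties. (Each end piece is the exterior of a tangle of three arcs.)

The pieces are glued along pairs of pants whose boundary curves are essential in the boundaries of the pieces. These pants are therefore incompressible. An outermost arc argument shows that ∂E_N is incompressible too.

Thicken G_N to a surface S_N, so that each wedge becomes a once-punctured torus and the long edge becomes a band. Use the same model, up to scale, in every shell and in the inner ball. The knot K_N = ∂S_N has genus at most 2.

Number the pieces from the outside, and take points of K_N in pieces i ≤ j. They are joined by an arc of K_N within the pieces numbered at least i − 1, of length O(2⁻ⁱ). If j ≥ i + 2, their distance is at least a constant times 2⁻ⁱ. Otherwise they lie, up to scale, in one of finitely many fixed piecewise linear configurations. So δ(K_N) is bounded independently of N.

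The exterior of K_N is obtained by gluing S_N × I to E_N along two copies of S_N. These are incompressible on both sides, so π₁(E_N) injects. The boundaries of the N shell pieces, pushed slightly inward, are thus disjoint incompressible closed surfaces in the exterior of K_N. No two are parallel, since the region between them contains the boundary torus. By Kneser–Haken finiteness, a given knot type occurs for only finitely many N. ∎

## §2. Upper bound for complexity

**Definition 4.** A *wall complex* is a finite union Y ⊂ S³ of polygons, forming a 2-complex, such that the complement of its regular neighborhood is a union of balls.

Let S be a compact surface transverse to Y. The points of ∂S ∩ Y are *punctures*. A *bigon* is a disk in a face bounded by an arc of S and a segment in the interior of an edge. We call S *reduced* if every bigon contains a puncture. The *size* of Y is the total number of sides of its faces plus the number of punctures.

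**Theorem 4.** *Let S be reduced with respect to a wall complex Y of size k. Let Θ be a component of S ∩ Y, and let c be a boundary component of a regular neighborhood of Θ in S. Then Δ(c) ≲ k + b₁(S).*

The estimate does not involve the number of intersections of S with the edges of Y. It also does not involve the position of S inside the complementary balls.

### 2.1. Parallel blocks

Thicken the vertices, edges and faces of Y to handles, and regard the complementary balls as 3-handles. We take the part F₀ of S in the thickened Y that contains Θ as the regular neighborhood of Θ.

If Θ misses the edges of Y, then c is unknotted. If c contains no puncture, it lies on the boundary of a 3-handle and is again unknotted. Assume that neither case occurs.

The surface F₀ meets the boundaries of the 3-handles in disjoint circles and arcs. Cap the circles with disjoint disks in the 3-handles. Push the arcs slightly into the 3-handles, enlarging F₀ by half-disks. We obtain a surface F such that c is isotopic to a component of ∂F. Since F has at most k boundary components, b₁(F) ≤ b₁(S) + k.

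Let T be the boundary of a thin neighborhood of F. It is a connected closed surface of genus g = b₁(F), and we place c on it. The handles cut T into disks, which we call *tiles*. So Λ = T ∩ Y is a connected graph whose complement in T is a union of disks.

An arc of Θ in a face gives two edges of Λ, unless it ends at a puncture. In that case it gives a single edge going around the puncture, which we call *special*. The curve c crosses each special edge at most once, and it meets Λ nowhere else.

Cut S³ along T. The handles fall into balls, which we call *blocks*. The following blocks are *parallel*:

- a block of an edge handle lying between two consecutive points of T on the edge;
- a block of a face handle corresponding to a quadrilateral bounded by two non-special edges of Λ and two segments in the interiors of edges of Y;
- a block of a 3-handle all of whose neighboring blocks are parallel.

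A block of the last kind meets its neighbors in a connected planar surface made of rectangles, hence in an annulus. So every parallel block is a product D² × I meeting T in D² × ∂I.

Fix one of the two sides M of T. The parallel blocks in M form an I-bundle ℬ over a surface Σ. The three kinds of blocks give the 0-, 1- and 2-handles of Σ. Put P = ℬ ∩ T, and let ρ: P → Σ be the double covering. Since ℬ is orientable, ρ is the orientation covering. The curve c misses P.

Divide the boundary of each non-parallel block into disks: its tiles, its contacts with other non-parallel blocks, and the components of its contact with ℬ. The last ones are vertical rectangles.

**Lemma 1.** *These divisions have O(k) vertices, edges and disks in total. Moreover, Σ has O(k) components and b₁(Σ; ℤ₂) ≲ k + g.*

*Proof.* The regions into which Λ cuts a face are the vertices of a tree. A leaf region either contains a vertex of Y or is a bigon of T. A bigon of T contains a puncture, because S is reduced. So there are O(k) leaves over all faces, and the regions of valence at least 3 have total valence O(k). A non-parallel region of valence 2 contains a vertex of Y or borders a special edge.

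Hence the non-parallel face blocks have O(k) sides in total. The non-parallel vertex and edge blocks clearly have O(k) contacts in total.

On a non-parallel block of a 3-handle, every rectangle of contact with ℬ ends on one of the contacts just counted. Every tile on it is adjacent to such a contact as well. This proves the first statement.

It follows that ∂Σ has O(k) components. Every component of Σ has nonempty boundary, since T is connected and P ≠ T. As P ⊂ T has genus at most g, the second statement follows. ∎

### 2.2. A spine adapted to both sides

In each face, the quadrilaterals of the parallel blocks, on both sides of T, arrange the edges of Λ into linear stacks. Number the edges of Λ stack by stack, consecutively along each stack. Then the two edges bounding any parallel face block have consecutive numbers.

Let τ be the minimum spanning tree of Λ for this numbering. We use one standard property: an edge with the largest number on some closed path without repeated edges does not belong to τ.

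Add 2g edges of Λ to τ so that the complement in T is one disk. Then remove vertices of valence 1, with their edges, for as long as possible. Call the resulting spine Γ. It does not depend on the side M.

**Lemma 2.** *For each side M, the graph ρ(Γ ∩ P) ⊂ Σ has O(k + g) vertices and edges, once vertices of valence 2 are disregarded.*

*Proof.* The graph consists of cores of 1-handles of Σ and of legs ending on ∂Σ. A leg leads to a non-parallel face block, so there are O(k) legs. There are no other vertices of valence 1, and all components, with at most one exception, contain a leg. It remains to bound the first Betti number.

The edges outside τ contribute at most 2g. So consider ρ(τ ∩ P). Each 1-handle of Σ corresponds to a pair of consecutive numbers, and these pairs are disjoint. Hence the 1-handles are linearly ordered, compatibly with the numbering of their lifts.

Suppose that ρ(τ ∩ P) contains an orientation-preserving closed path without repeated edges. Its largest edge has a lift e ∈ τ. The lift of the path through e is closed, and e is its largest edge. This contradicts the property of τ.

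Thus every simple cycle in ρ(τ ∩ P) is one-sided. Two distinct cycles cannot meet, since their union would contain a closed path of the forbidden kind. Disjoint one-sided curves are independent in H₁(Σ; ℤ₂). So there are O(k + g) cycles, by Lemma 1. ∎

### 2.3. Proof of Theorem 4

By Lemmas 1 and 2, Σ has a triangulation with O(k + g) triangles that contains ρ(Γ ∩ P) and the endpoints of the contacts with the non-parallel blocks. It divides ℬ into O(k + g) prisms.

On the non-parallel blocks, draw the vertical edges of the adjacent prisms and the parts of Γ and c lying on their tiles. Note that Γ misses the tiles in the 3-handles, and that Γ and c have O(k) arcs outside P.

We obtain a decomposition of M into polyhedral balls with O(k + g) incidences in total. Its 1-skeleton contains Γ ∪ c.

Do this on both sides of T, and insert a collar T × I between them. The rectangles of Γ × I cut the collar into a single ball. This adds O(k + g) incidences. Barycentric subdivisions now give a simplicial triangulation of S³ with O(k + g) tetrahedra that contains c. ∎

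## §3. Spanning surfaces and balls

Let S be a minimal surface for a nontrivial knot K, and put b = b₁(S). A simple closed curve in S is *essential* if it bounds no disk in S. A proper arc is *essential* if it cuts off no disk. A subset of S³ is *essential* if it contains an essential curve or arc of S.

Disjoint essential curves and arcs fall into O(b) parallelism classes. All spheres in this section are transverse to S and K.

### 3.1. Disjoint balls

**Lemma 3.**

1. *Let D be a disk disjoint from K and transverse to S, with ∂D ⊂ S. Then all curves of D ∩ S are inessential.*
2. *A ball that misses K, or meets it in one unknotted arc, is inessential.*

*Proof.* 1) Otherwise take an essential curve innermost on D, and remove the inessential curves inside it by disk swaps. Compress S along the resulting disk, and discard a closed component if one appears. This decreases b₁(S), which is impossible.

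2) Let B be the ball. By part 1, all closed curves of S ∩ ∂B bound disks in S. If B misses K, then S ∩ B lies in these disks.

In the other case S ∩ ∂B has exactly one arc, and it separates S. The set S ∩ B lies in those disks and in the part S₁ of S on the side of K ∩ B. After disk swaps, S₁ lies in B and spans an unknot. By minimality S₁ is a disk. ∎

**Lemma 4.** *Let B₁, …, B_m be disjoint essential balls. Suppose that K ∩ B_i ⊂ I_i, where I₁, …, I_m are disjoint arcs of K. Then m ≲ b.*

*Proof.* Choose an essential curve or arc in the interior of each B_i. It suffices to show that no three of them are parallel. Suppose that those in B₁, B₂, B₃ are.

If they are arcs, they lie in a rectangle in S whose two sides on K each meet I₁, I₂ and I₃. An arc of a circle that meets three disjoint arcs contains one of them. So the two sides intersect, a contradiction.

If they are closed curves, they lie in an annulus A ⊂ int S bounded by two of them. Each sphere ∂B_i meets A in at least one core curve. Take such a curve innermost on ∂B_i, and the disk it bounds there.

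Remove the remaining intersections of these disks with A by disk swaps. We get disjoint disks D₁, D₂, D₃ that meet A only along their boundaries, with D_i ∩ K ⊂ I_i. By Lemma 3, each D_i meets K.

These disks show that the exterior of A is a solid torus, and they cut it into three balls. Map this solid torus to a circle, sending D_i to a point z_i and the three balls to the three arcs between these points.

Shorten I_i so that its endpoints lie on D_i. Its image is a loop missing the other two points, so it has degree 0. The three remaining arcs of K run through the three arcs of the circle, one each. Hence K has linking number ±1 with the core of A. But this core can be pushed off S, so the linking number is even. ∎

### 3.2. Nested balls

Let Q₁ ⊃ Q₂ ⊃ … ⊃ Q_n be balls, each in the interior of the previous one. Assume that

$$K\cap Q_{j+1}\ \text{ lies in a single component of }\ K\cap Q_j. \tag{1}$$

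Let Z_j be the closed shell between ∂Q_j and ∂Q_{j+1}. A *crossing* of Z_j is a component of K ∩ Z_j that joins its two boundary spheres. Each crossing contains an endpoint of the component in (1). Therefore *each Z_j has at most two crossings*.

**Lemma 5.** *There is a set of O(b) exceptional indices with the following property. Suppose that none of u, …, v − 1 is exceptional, and let W = Q_{u+1} ∖ Q_{v−1}.*

1. *Every essential closed curve of S in W is unknotted.*
2. *If W contains an essential arc, then there is a rectangle R ⊂ S with two sides on K and two essential ends, one on ∂Q_u and one on ∂Q_v. Every essential arc in W is parallel to these ends.*

*Proof.* Cut S along all essential components of its intersections with the spheres ∂Q_j. Call a piece *thin* if it is a rectangle between two of these arcs or an annulus between two of these curves. Call it *thick* otherwise. If all pieces are thin, in which case S is a Möbius band, declare one of them thick. By Euler characteristic there are O(b) thick pieces.

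From each piece remove the disks cut off by the inessential intersections with the spheres. What remains is connected and contains the arcs and curves along which we cut the piece. We call it the *body* of the piece. It lies in one shell Z_j, or outside Q₁, or inside Q_n. Declare j exceptional if Z_j contains the body of a thick piece.

Let β ⊂ W be an essential curve or arc. It misses the bodies of the thick pieces, and it does not lie in a removed disk. So it lies in a maximal union R′ of consecutive thin pieces. This union is an annulus or a rectangle, and β is parallel to its ends. The ends lie on spheres, which proves part 1.

Let β be an arc. Each end of R′ belongs to the body of a thick piece, so it lies outside int Q_u or inside Q_v. Both sides of R′ meet W. If both ends were outside, Z_u would have four crossings. If both were inside, Z_{v−1} would have four crossings.

So R′ runs from the outside to the inside, and its sides contain both crossings of Z_u. In particular R′ does not depend on β. Consecutive cutting arcs in R′ lie on equal or adjacent spheres. Hence R′ contains the required rectangle R. ∎

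## §4. Proof of Theorem 1

Fix a rectifiable representative of the knot whose distortion is at most 2δ(K). We now denote the curve by K and its distortion by δ. Place it in the middle third of the unit cube. Note that a set of diameter r meets K inside an arc of length at most 2δr.

Let h be the least integer with 10ʰ ≥ 1000δ, so h ≲ log δ. Put s_d = 10⁻ᵈ and r_j = s_{hj}.

### 4.1. Boxes

The unit cube is the box of depth 0. A box B of depth d will have sides in [s_d/4, s_d]. To subdivide it, divide each side into at most 20 equal parts of length between s_{d+1}/2 and 3s_{d+1}/4. Then shift each cutting plane by at most s_{d+1}/8. The pieces are the boxes of depth d + 1, and the sections of B by the planes are the *walls* in B.

Averaging over the shift, we can choose each wall so that its number of intersections with K is

$$\lesssim \operatorname{length}(K\cap B)/s_d\ \lesssim\ \delta. \tag{2}$$

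We also choose the walls generically, so that no puncture lies on two walls.

Let Y_d be the union of the boundaries of the boxes of depth d. Its faces are the rectangles in which two such boxes meet, or in which one meets the boundary of the cube. Its vertices are the corners of these rectangles. Each box of depth d carries O(1) faces and vertices of Y_d.

Since K is tame, finitely many balls, each meeting K in one unknotted arc, cover K by their interiors. Choose D = hn so large that every set of diameter 2s_D meeting K lies in one of them. By Lemma 3, all boxes of depth D are inessential for every minimal surface.

*Remark.* The curve K need not be piecewise linear. We deal with this as in [14, §§2.3–2.4]. There is a PL structure on S³ in which K is PL and which is standard away from K. By Pardon's straightening lemma, a surface that is PL near an isolated intersection with K, except at that point, can be modified in an arbitrarily small neighborhood so that it becomes PL and meets K there at most once, transversally. We apply this to the walls of Y_D and to the cubes used below. It preserves their combinatorics and the bound (2). All metric estimates below leave room for such a perturbation.

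For a minimal surface transverse to Y_D, let w_d be its number of intersections with the edges of Y_d. Fix a minimal surface S for which (w₀, …, w_D) is lexicographically least.

**Lemma 6.** *For every d ≤ D, every bigon of S in a face of Y_d contains a puncture.*

*Proof.* Otherwise push an outermost bigon without punctures across the edge, by an ambient isotopy fixing K. This decreases w_d by 2 and increases none of w₀, …, w_{d−1}. ∎

### 4.2. Special points

Every essential box B meets K, by Lemma 3. If B has depth d, choose an arc I_B ⊃ K ∩ B of length at most 4δs_d (possibly the whole of K).

Boxes with disjoint arcs are not nested, so they become disjoint after a slight shrinking. By Lemma 4, at most O(b) of the arcs I_B are pairwise disjoint. If a finite family of arcs on a circle has at most m pairwise disjoint members, then some set of m + 1 points meets all of them. So there are O(b) *special points* on K such that every I_B contains one.

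A box of depth d < D is *marked* if it is essential, or if it meets the cube of half-side s_d centered at a special point. The parent of a marked box is marked. A *leaf* is an unmarked box with a marked parent. The leaves are inessential and they tile the unit cube.

A marked box B of depth d lies within distance 6δs_d of a special point. Moreover, K ∩ B lies within arclength 4δs_d of that point. So the marked boxes of depth d contain a total length ≲ bδs_d of K. An arc of length ℓ meets O(1 + ℓ/s_d) boxes of depth d. Together with (2), this gives the following.

**Lemma 7.** *For each d there are O(bδ) marked boxes of depth d, and the walls in them carry O(bδ) punctures in total.* ∎

The number of depths is not bounded in terms of b and δ. We next discard most of them.

### 4.3. Necks

For a special point p and 1 ≤ j ≤ n, let Q_j(p) be a generic cube centered at p with half-side between r_j and 1.1r_j, made transverse to S. By the choice of h, these balls satisfy (1).

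Call an index j, with 1 ≤ j < n, *bad* if for some special point p one of the following holds:

- j is exceptional in Lemma 5 for the balls Q_j(p);
- Z_j(p) contains another special point.

There are O(b²) bad indices. A *gap* is a maximal run u − 2, …, v + 1 of indices that are not bad, provided that v − u ≥ 10. There are O(b²) gaps.

Fix a gap. For special points p and p′, either p′ ∈ Q_{v+2}(p) or p′ ∉ Q_{u−2}(p). So the special points split into clusters. Choose one point p in each cluster. The *extended shells* Q_{u−1}(p) ∖ int Q_{v+1}(p), over all gaps and all clusters, are pairwise disjoint.

Let U_j(p) be the union of the boxes of depth hj that meet the cube of half-side r_j centered at p. There are O(1) such boxes, and all are marked. We have

$$Q_{j+1}\subset \operatorname{int}U_j,\qquad U_j\subset\operatorname{int}Q_{j-1}.$$

Moving points straight toward their nearest points in that cube shows that U_j and its interior are contractible.

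The *neck* of the cluster is

$$W=\operatorname{int}U_{u+2}(p)\setminus U_{v-2}(p)\ \subset\ Q_{u+1}(p)\setminus Q_{v-1}(p).$$

Its closure is a union of leaves. All leaves not contained in the closure of a neck are *visible*. Let Y be the union of the boundaries of the visible leaves. The components of S³ ∖ Y are the open visible leaves, the necks, and the outside of the unit cube. Hence

$$\text{every essential curve or arc of } S \text{ that misses } Y \text{ lies in a neck.} \tag{3}$$

**Lemma 8.** *Y has a cell structure in which each component is a wall complex of size ≲ b³δ log δ, with respect to which S is reduced.*

*Proof.* Consider one component of Y. Its complementary regions are open boxes, sets int U_{u+2}, and the outside of a set U_{v−2} or of the unit cube. All of them are acyclic. A compact acyclic 3-submanifold of S³ is a ball, so the complement of a regular neighborhood of the component is a union of balls.

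Call a depth d *hidden* if h(u + 3) ≤ d ≤ h(v − 2) for some gap. The number of other depths is ≲ b²h.

A leaf or marked box of depth d lies within 60δs_d of a special point. If d ≥ h(u + 3), it therefore lies in int U_{u+2}(p) for some cluster. A leaf in U_{v−2}(p) has depth greater than h(v − 2). Consequently no visible leaf has hidden depth. Also, two visible leaves that touch cannot have a hidden depth between their depths. By Lemma 7 there are ≲ b³δh visible leaves.

A puncture of Y lies on a wall in an ancestor of a visible leaf. The walls in marked boxes of non-hidden depth carry ≲ b³δh punctures. Suppose that the ancestor has hidden depth. Then the leaf lies in some U_{v−2}(p). The puncture lies on the boundary of, or on a wall in, one of the O(1) boxes forming this set. By (2), each of the O(b³) necks contributes O(δ) such punctures.

It remains to choose the faces. For every visible leaf of depth d, take the faces of Y_d on its boundary. Any two of these *initial* rectangles are nested or have disjoint interiors. As long as a face of some Y_d in our collection properly contains an initial rectangle, replace it by the O(1) faces of Y_{d+1} that it contains.

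Each replaced face lies on the boundary of a marked box whose depth lies between the depths of two touching visible leaves. This depth is not hidden. So the process ends with a tiling of Y by ≲ b³δh rectangles, each of which is a face of some Y_d.

On each such rectangle mark the O(1) vertices of the corresponding Y_d, and take all these points as vertices of Y. The total number of sides is then ≲ b³δh. Every bigon in this structure is a bigon in some Y_d, so S is reduced by Lemma 6. ∎

### 4.4. Bands

Call a neck *active* if it contains an essential arc. Let s be the number of active necks. For each active neck W choose such an arc α_W ⊂ W. Let R_W be the rectangle given by Lemma 5, with sides a_W, a′_W ⊂ K.

Each side of R_W contains a crossing of each of Z_u, …, Z_{v−1}. So it contains exactly one, and the rest of K contains none. The rest of K thus consists of an arc outside Q_{u+1} and an arc inside Q_{v−1}.

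The rectangles R_W are pairwise disjoint. Indeed, their ends are disjoint, so otherwise an end of some R_{W′} would lie in some R_W. Being essential, it would join a_W to a′_W. This end lies outside the extended shell of W. Both sides of R_W would then leave that shell and return, giving four crossings of Z_{u−1} or of Z_v.

Let L be the link obtained from K by replacing the sides of all the R_W with their ends. For each active neck put

$$\Sigma_W=\partial Q_{u+2},\qquad Z_W=Z_{u+1}\cup Z_{u+2}.$$

The link L misses every Z_W. The s spheres Σ_W divide S³ into s + 1 regions, and each region contains a part of L. On the other hand, L has at most s + 1 components. So each region contains exactly one component.

Thus L is totally split, and K is a band sum of its components along the bands R_W. Let J be the connected sum of these components.

*Proof of statement 1.* Cut S along all the arcs α_W, and call the result S′. Its boundary is isotopic to L. Cutting along a second parallel copy of an arc only splits off a disk. Hence L has O(b) knotted components.

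Every proper arc of S′ that misses Y cuts off a disk from S′. To see this, slide its endpoints off the copies of the α_W, obtaining a proper arc of S that misses Y. If this arc is essential in S, then by (3) and Lemma 5 it is parallel to one of the α_W. In either case it is inessential in S′.

Let c be a knotted component of ∂S′. Consider the components Θ of S ∩ Y that meet c. Every arc in the frontier of a regular neighborhood of such a Θ cuts off a disk from S′.

Suppose that each such Θ lies in one of its own disks. Pushing c across the outermost of these disks makes it disjoint from Y. Then c is unknotted, by (3) and Lemma 5, which is a contradiction.

So some Θ lies in none of its disks. Pushing across these disks shows that c is isotopic to a boundary component of a regular neighborhood of Θ. Theorem 4 and Lemma 8 give Δ(c) ≲ b³δ log δ. Summing over the O(b) knotted components, we obtain Δ(J) ≲ b⁴δ log δ. ∎

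### 4.5. The knot group

*Proof of statement 2.* Let G be the graph formed by L and the arcs a_W. Sliding a′_W across R_W toward a_W, we isotope K into a thin neighborhood of G.

The exterior of K is then obtained from the exterior of G by attaching one 2-handle for each band. This handle separates the two sides of the band. It identifies the meridians of L at the two ends of a_W, transported along a_W.

Let σ_W ∈ π(K) be the class of a meridian of the edge a_W, that is, of a loop around the band. Let N be the normal closure of all the σ_W.

The quotient π(K)/N is obtained from π₁(S³ ∖ L) by imposing the identifications of meridians just described. This group, together with the images of the meridian and the longitude, depends only on the homotopy classes of the arcs a_W in the exterior of L.

Since a_W contains only one crossing of each of Z_{u+1} and Z_{u+2}, we have the following:

$$\text{between its first and last points on } \Sigma_W, \text{ the arc } a_W \text{ stays in } Z_W. \tag{4}$$

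The shell Z_W is simply connected and misses L. So a_W is homotopic to an arc that meets Σ_W once and misses the other spheres. For such arcs the band sum is J, and the loops σ_W are trivial. Therefore π(K)/N ≅ π(J), with the meridian and the longitude preserved.

It remains to show that N is perfect. Put E_W = Z_W ∖ G. Only the edge a_W of G meets Z_W. Since Z_W is simply connected, π₁(E_W) is normally generated by meridians of a_W. So its image H_W in π(K) lies in N.

Consider the meridians of a_W at its intersections with Σ_W. By (4) they are all homologous in E_W. The punctured sphere Σ_W ∖ G shows that their signed sum is zero in H₁(E_W). The signs add up to ±1, because Σ_W separates the endpoints of a_W.

Hence each of these meridians is null-homologous in E_W. A conjugate of σ_W thus lies in [H_W, H_W] ⊂ [N, N]. It follows that N = [N, N], and Theorem 1 is proved. ∎

## §5. Consequences

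### 5.1. Finiteness

*Proof of Corollary 1.* By Theorem 1 there are finitely many possibilities for J. A perfect subgroup of π(K) lies in the second derived subgroup, so K and J have the same Alexander module. A band sum is smoothly concordant to the corresponding connected sum, by Miyazaki [12]. ∎

To prove Theorem 2 we exclude perfect subgroups. Residual properties of knot groups play a similar role in Gordon's work on ribbon concordance [6].

**Lemma 9.** *If K is fibered or homogeneous, then π(K) has no nontrivial perfect subgroup.*

*Proof.* The knot has an incompressible Seifert surface F with nonsingular Seifert matrix whose exterior M is a handlebody. For fibered knots this is clear. For homogeneous knots, which include the alternating and the positive ones, Seifert's algorithm gives such a surface, by Cromwell [4].

The commutator subgroup π′ is the fundamental group of an infinite chain of copies of M glued along F. Both inclusions F → M are rational homology equivalences. Hence so is the inclusion of each copy of M in the chain.

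By Stallings' theorem [15], a homomorphism that is bijective on H₁( ; ℚ) and surjective on H₂( ; ℚ) induces injections on the quotients by the rational lower central series. In the free group π₁(M), the terms of this series intersect trivially. So the intersection of the lower central series of π′ meets every conjugate of every vertex group trivially.

A perfect subgroup of π(K) lies in this intersection. It therefore acts freely on the Bass–Serre tree of the chain, and is free. Being perfect, it is trivial. ∎

*Proof of Theorem 2.* By Lemma 9, the epimorphism of Theorem 1 is an isomorphism. It preserves the meridian and the longitude, so K and J are equivalent by Waldhausen's theorem [18]. ∎

The same proof applies to any knot whose group has no nontrivial perfect subgroup.

### 5.2. Two-bridge knots and sharpness

**Corollary 2.** *A two-bridge knot with crossing number c satisfies c ≲ b⁴δ log δ. In particular, δ ≳ c/log c for twist knots, and the same holds with a constant depending on b for all two-bridge knots.*

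*Proof.* The double branched cover of the two-bridge knot with fraction p/q is the lens space L(p,q). It has a triangulation with 2Δ(K) tetrahedra. Lackenby and Purcell [11, Theorem 1.1] proved that the number of tetrahedra in any triangulation of L(p,q) is at least an absolute constant times the sum of the partial quotients of p/q. This sum equals c. Two-bridge knots are alternating, so Theorem 2 applies. ∎

For b = 1 this gives δ(T_{2,q}) ≳ q/log q, which matches Studer's upper bound. Therefore the factor δ log δ in Theorem 2 cannot be replaced by any function of smaller order. We do not know the best power of b.

## References

1. I. Agol, J. Hass, W. Thurston, *The computational complexity of knot genus and spanning area*, Trans. Amer. Math. Soc. 358 (2006).
2. S. Anisov, *Towards lower bounds for complexity of 3-manifolds: a program*, arXiv:math/0103169.
3. R. Blair, M. Campisi, S. Taylor, M. Tomova, *Distortion and the bridge distance of knots*, arXiv:1705.08490.
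4. P. Cromwell, *Homogeneous links*, J. London Math. Soc. 39 (1989).
5. R. Fox, *A remarkable simple closed curve*, Ann. of Math. 50 (1949).
6. C. Gordon, *Ribbon concordance of knots in the 3-sphere*, Math. Ann. 257 (1981).
7. M. Gromov, *Filling Riemannian manifolds*, J. Differential Geom. 18 (1983).
8. M. Gromov, L. Guth, *Generalizations of the Kolmogorov–Barzdin embedding estimates*, Duke Math. J. 161 (2012).
9. M. Lackenby, *The crossing number of composite knots*, J. Topol. 2 (2009).
10. M. Lackenby, J. Purcell, *The triangulation complexity of fibred 3-manifolds*, Geom. Topol. 28 (2024).
11. M. Lackenby, J. Purcell, *The triangulation complexity of elliptic and sol 3-manifolds*, arXiv:2212.04683.
12. K. Miyazaki, *Band-sums are ribbon concordant to the connected sum*, Proc. Amer. Math. Soc. 126 (1998).
13. R. Myers, *Excellent 1-manifolds in compact 3-manifolds*, Topology Appl. 49 (1993).
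14. J. Pardon, *On the distortion of knots on embedded surfaces*, Ann. of Math. 174 (2011).
15. J. Stallings, *Homology and central series of groups*, J. Algebra 2 (1965).
16. L. Studer, *Note on the distortion of (2,q)-torus knots*, arXiv:1502.01919.
17. S. Vasudevan, *Knot distortion via curve combinatorics*, arXiv:2510.01095.
18. F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).
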